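\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\PBD}{\mathrm{PBD}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}

\title{Properly Learning Poisson Binomial Distributions\\ with Optimal Sample Size in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Poisson Binomial Distribution (PBD) of order $n$ is the law of a sum of $n$ independent Bernoulli variables with arbitrary means. We study \emph{proper} learning: from samples of an unknown PBD, find a PBD within total variation distance $\eps$ of it. Daskalakis, Diakonikolas and Servedio did this in time $(1/\eps)^{O(\log^2(1/\eps))}$. The best previous bound, due to Diakonikolas, Kane and Stewart, is $(1/\eps)^{O(\log\log(1/\eps))}$, and whether polynomial time suffices was left open.

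We give a proper learner that succeeds with probability $1-\delta$ from
$O\big((\sqrt{\log(1/\eps)}+\log(1/\delta))/\eps^2\big)$ samples and runs in time \emph{linear} in the number of samples. Both bounds are optimal up to constant factors, even among non-proper learners. The main step is to show that the PBDs whose tail probabilities lie in prescribed intervals form a curved polytope on which the simplex method never gets stuck.
\end{abstract}

\section{Introduction}

Imagine a company that operates $n$ wind turbines. On a given day each turbine is available with its own probability, independently of the others, and the records show only how many were available. The company's planning software accepts one kind of input: a list of $n$ probabilities. A histogram of the daily totals is therefore of no use to it. \emph{How quickly can the records be turned into a list of probabilities that reproduces the distribution of the totals?} We show that, up to a constant factor, this takes no longer than reading the records.

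For $p\in[0,1]^n$, the \emph{Poisson Binomial Distribution} $\PBD(p)$ is the law of $X_1+\dots+X_n$, where the $X_i$ are independent Bernoulli variables with $\E[X_i]=p_i$. We call $n$ its \emph{order} and the $p_i$ its \emph{parameters}.

We use the learning model of Daskalakis, Diakonikolas and Servedio~\cite{DDS}. The learner receives $n,\eps,\delta$ and independent draws from an unknown PBD $X$ of order $n$. With probability at least $1-\delta$ it must output a distribution $\hat X$ with $\dtv(X,\hat X)\le\eps$. It is \emph{proper} if $\hat X$ is a PBD of order $n$, given by its parameters.

\subsection{Our results.}

Our main result determines both the sample complexity and the running time of proper learning.

\begin{theorem}[\bf Main Theorem]\label{thm:main}
There is an algorithm that, given $n\ge1$, $\eps,\delta\in(0,1/2)$ and
\[
m=O\!\left(\frac{\sqrt{\log(1/\eps)}+\log(1/\delta)}{\eps^2}\right)
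\]
samples from an unknown PBD $X$ of order $n$, outputs with probability at least $1-\delta$ a PBD $\hat X$ of order $n$ with $\dtv(X,\hat X)\le\eps$. It performs $O(m)$ operations on words of $O(\log(nm))$ bits, hence $\tilde O(m\log n)$ bit operations. The hypothesis has $O(\log(1/\eps))$ distinct parameters, which are listed with their multiplicities.
\end{theorem}

For large $n$, every learner, proper or not, needs $\Omega(\sqrt{\log(1/\eps)}/\eps^2)$ samples to succeed with probability $9/10$~\cite{DKSa}. For $\delta\le1/10$, a single coin already requires $\Omega(\log(1/\delta)/\eps^2)$. So the number of samples and the number of word operations are both optimal.

Theorem~\ref{thm:main} rests on an algorithm for a fitting problem in which no samples appear.

\begin{theorem}[\bf Fitting a PBD to tail constraints]\label{thm:fit}
Let $0\le t_1<\dots<t_d\le n+1$ be integers, let $\eta\in(0,1/10]$, and let $[\alpha_j,\beta_j]\subseteq[0,1]$, $1\le j\le d$, be intervals with
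\[
\alpha_1\ge 9/10,\quad \beta_1=1,\quad \alpha_d=0,\quad \beta_d\le 1/10 .
\]
All inputs are rationals of $O(\log(n/\eta))$ bits. Put $W=\min\{t_d-t_1,\lceil\sqrt n\,\rceil\}$. There is a randomized algorithm {\tt Fit} that performs
\[
W\cdot\big(d\log(n/\eta)\big)^{O(\sqrt d)}
\]
bit operations and outputs either ``fail'' or a PBD $Y$ of order $n$ with at most $d+2$ distinct parameters, each of $O(\log(n/\eta))$ bits. If some PBD $Z$ of order $n$ has $\Pr[Z\ge t_j]\in[\alpha_j,\beta_j]$ for all $j$, then with probability at least $1/2$ the output satisfies $\Pr[Y\ge t_j]\in[\alpha_j-\eta,\beta_j+\eta]$ for all $j$.
\end{theorem}

The conditions on the first and last intervals lose no generality, since one may add the vacuous thresholds $0$ and $n+1$.

\subsection{Related work.}

The table lists the known bounds for constant $\delta$, with factors of $\log n$ omitted from the running times.

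\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lccc}
\hline
 & Proper & Samples & Time\\
\hline
\cite{DDS}, Theorem 1(1) & no & $\tilde O(1/\eps^3)$ & $\tilde O(1/\eps^3)$\\
\cite{DKSa} & no & $O(\sqrt{\log(1/\eps)}/\eps^2)$ & $O(\sqrt{\log(1/\eps)}/\eps^2)$\\
\cite{DDS}, Theorem 1(2) & yes & $\tilde O(1/\eps^2)$ & $(1/\eps)^{O(\log^2(1/\eps))}$\\
\cite{DKSa} & yes & $\tilde O(1/\eps^2)$ & $(1/\eps)^{O(\log(1/\eps))}$\\
\cite{DKSb} & yes & $\tilde O(1/\eps^2)$ & $(1/\eps)^{O(\log\log(1/\eps))}$\\
Theorem~\ref{thm:main} & yes & $O(\sqrt{\log(1/\eps)}/\eps^2)$ & $O(\sqrt{\log(1/\eps)}/\eps^2)$\\
\hline
\end{tabular}
\end{center}

The proper learners of~\cite{DDS,DKSa} search an $\eps$-cover of the PBDs, following the construction of Daskalakis and Papadimitriou~\cite{DP}. Such covers have size $(1/\eps)^{\Omega(\log(1/\eps))}$~\cite{DKSa}. Diakonikolas, Kane and Stewart~\cite{DKSb} got past this barrier by proving that $O(\log(1/\eps))$ distinct parameters suffice. They enumerate the multiplicities and solve a polynomial system for each choice. Both steps take superpolynomial time, and they ask for a polynomial-time algorithm. Theorem~\ref{thm:main} answers that question. It also gives the proper learner with $\tilde O(\log(n)/\eps^2)$ bit operations requested at the end of~\cite{DDS}. The sample size $O(1/\eps^2)$ hoped for there is ruled out by~\cite{DKSa}, and we attain the optimal one.

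Our structural results have classical precursors. Hoeffding~\cite{Hoe} found the PBDs with extremal tails given the mean, and Gleser~\cite{Gle} compared tails under majorization of the parameters. Arnold, Givental and Kostov~\cite{Arn,Giv,Kos} studied real vectors with prescribed first $k$ power sums, and showed that the extremes of the next power sum are characterized by an alternating pattern of multiplicities. Lemma~\ref{lem:local} is an analogue of their result for tail probabilities constrained to intervals, and was suggested by it.

\subsection{Our approach.}

Sorted parameter vectors form a simplex, whose facets say that two consecutive parameters coincide. Upper and lower bounds on $d$ tail probabilities cut out a region of this simplex that need not be convex. We observe that the Jacobian of the tail probabilities is totally positive. Together with a theorem of Gale and Nikaid\^o~\cite{GN}, this shows that a locally optimal vertex of any face of the region is globally optimal on that face, when the objective is one more tail probability.

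This is the property needed by the subexponential pivoting rule of Kalai~\cite{Kal} and Matou\v sek, Sharir and Welzl~\cite{MSW}. The pivots find the right multiplicities, so there is no need to enumerate them. Each pivot follows a curve, which we trace numerically in time roughly proportional to the standard deviation. This gives Theorem~\ref{thm:fit}.

For learning we may assume, as in~\cite{DDS}, that the standard deviation is $O(1/\eps)$. Then $d=O(\log(1/\eps))$ thresholds suffice, and a call to {\tt Fit} costs $(1/\eps)^{1+o(1)}$. The tails must be known to accuracy somewhat better than $\eps$, which an optimal-size sample does not provide. However, the sample is too inaccurate at only $\tilde O(\sqrt{\log(1/\eps)})$ thresholds near the mean, and there we can afford to try all possibilities. A smoothed empirical distribution, as in~\cite{DKSa}, selects among the results.

\subsection{Preliminaries.}

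We identify a random variable with its law and write $X(t)=\Pr[X=t]$. Thus $\dtv(X,Y)=\frac12\sum_t|X(t)-Y(t)|$. The letter $C$ denotes sufficiently large absolute constants, and $\tilde O(f)$ means $O(f\log^{O(1)}f)$.

\paragraph{Basic facts.} PBDs are unimodal, and $\dtv(\PBD(p),\PBD(q))\le\sum_i|p_i-q_i|$. Let $X=\PBD(p)$ have mean $\mu$, variance $\sigma^2$ and characteristic function $\phi(\theta)=\E[e^{\mathrm i\theta X}]$. Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\Pr[|X-\mu|\ge u]\le 2\exp\big(-u^2/(2\sigma^2+u)\big)\qquad(u>0).
\end{equation}
From $|\phi(\theta)|^2=\prod_i(1-4p_i(1-p_i)\sin^2(\theta/2))$ and Fourier inversion we get
\begin{equation}\label{eq:char}
|\phi(\theta)|\le e^{-2\sigma^2\theta^2/\pi^2}\quad(|\theta|\le\pi),\qquad\qquad \max_t X(t)\le1/\sigma .
\end{equation}

\paragraph{Cited tools.} We use the following three results.

\begin{lemma}[Lemma 6 of \cite{DDS}]\label{lem:moments}
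From $O(\log(1/\delta)/\eps^2)$ samples of a PBD one can compute, in linear time, $\hat\mu\in[0,n]$ and $\hat\sigma^2\ge0$ such that with probability at least $1-\delta$ we have $|\hat\mu-\mu|\le\eps\sigma$ and $|\hat\sigma^2-\sigma^2|\le\eps\sigma\sqrt{4\sigma^2+1}$.
\end{lemma}

\begin{lemma}[\cite{Rol,BL}; combine Lemmas 1 and 2 of \cite{DDS}]\label{lem:tp}
Two PBDs with means $\mu_1,\mu_2$ and variances $\sigma_1^2,\sigma_2^2\ge\sigma_0^2>0$ are at total variation distance
$O\big((|\mu_1-\mu_2|+1)/\sigma_0+(|\sigma_1^2-\sigma_2^2|+1)/\sigma_0^2\big)$.
\end{lemma}

\begin{lemma}[\cite{GN}]\label{lem:gn}
Let $F$ be a differentiable map from a closed box in $\mathbb R^k$ to $\mathbb R^k$. Suppose that all principal minors of its Jacobian are positive throughout the box. If $z\ge z'$ and $F(z)\le F(z')$ coordinatewise, then $z=z'$.
\end{lemma}

\section{Properly learning a sum of Bernoulli random variables in linear time}\label{sec:learn}

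In this section we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:fit}. It suffices to achieve error $O(\eps)$ when $\eps$ is a sufficiently small power of $2$. Let $\mu$ and $\sigma^2$ be the mean and variance of the target $X$, and set
\[
L=\lceil\ln(1/\eps)\rceil,\qquad \eta=\eps/L^2,\qquad m=\big\lceil C(\sqrt L+\ln(1/\delta))/\eps^2\big\rceil .
\]

\paragraph{Location and scale.} Apply Lemma~\ref{lem:moments} with accuracy $1/10$. Let $x_0$ be the integer nearest to $\hat\mu$, and let $s=\lceil2\sqrt{\hat\sigma^2+1}\,\rceil$. With probability at least $1-\delta/4$ we have $|\hat\mu-\mu|\le\sigma/10$ and $|\hat\sigma^2-\sigma^2|\le\sigma^2/4+1/20$, and therefore
\begin{equation}\label{eq:scale}
|x_0-\mu|\le s,\qquad \sigma+1\le s\le4(\sigma+1).
\end{equation}
We assume~\eqref{eq:scale} from now on. The algorithm appears in Figure~\ref{fig:learn}, and the next subsections describe its steps.

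\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
{\tt Learn}$(n,\eps,\delta)$
\begin{enumerate}
\item Compute $x_0$ and $s$. If $s>8/\eps$, return the Binomial distribution of Lemma~\ref{lem:heavy}.
\item Draw $m$ fresh samples and form their histogram on the window $J$ of Section~\ref{sec:grid}.
\item Compute the list $\mathcal Y$ of Lemma~\ref{lem:list} and the function $H$ of Lemma~\ref{lem:smooth}.
\item For each $y\in\mathcal Y$, run {\tt Fit} $\lceil\log_2(4/\delta)\rceil$ times with order $n_+-n_-$ (Lemma~\ref{lem:order}), thresholds $t_j-n_-$, intervals $[y_j-\eta,y_j+\eta]\cap[0,1]$ and accuracy $\eta$. Append $n_-$ ones and $n-n_+$ zeros to the parameters of each output.
\item Among the resulting PBDs $Y$, return one that minimizes $\sum_{t\in J}|Y(t)-H(t)|$ to within $\eps$.
\end{enumerate}
\end{minipage}}
\caption{The proper learner.}\label{fig:learn}
\end{figure}

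\subsection{Learning when the variance is large.}

This case is handled in~\cite{DDS}. We include the short argument.

\begin{lemma}\label{lem:heavy}
If $s>8/\eps$, then with $O(m)$ samples and word operations one can find, with probability at least $1-\delta/4$, a Binomial distribution with at most $n$ trials that is $O(\eps)$-close to $X$.
\end{lemma}

\begin{proof}
Here $\sigma\ge1/\eps$. Apply Lemma~\ref{lem:moments} with accuracy $\eps$, and let $v=\min\{\hat\sigma^2,\hat\mu(1-\hat\mu/n)\}$. Cauchy--Schwarz gives $\sigma^2\le\mu(1-\mu/n)$, and $x(1-x/n)$ is $1$-Lipschitz on $[0,n]$. Hence $|v-\sigma^2|\le3\eps\sigma^2$. Put $\hat p=1-v/\hat\mu\in[\hat\mu/n,1)$ and $\hat n=\lfloor\hat\mu/\hat p\rfloor\le n$. The mean and variance of $\mathrm{Bin}(\hat n,\hat p)$ are within $1$ of $\hat\mu$ and $v$. Lemma~\ref{lem:tp} completes the proof.
\end{proof}

\subsection{Reducing to few thresholds and small order.}\label{sec:grid}

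For the rest of Section~\ref{sec:learn} assume $s\le8/\eps$. Define
\[
J=\{t\in\{0,\dots,n\}:|t-x_0|\le C(s\sqrt L+L)\},\qquad
\theta_0=\frac{300\lceil\sqrt L\,\rceil}{s},\qquad
h=\max\Big\{1,\Big\lfloor\frac1{2\theta_0}\Big\rfloor\Big\}.
\]
Then $|J|=O(\sqrt L/\eps)$, and $\Pr[X\notin J]\le\eps^{10}$ by~\eqref{eq:bern}. Let the thresholds $t_1<\dots<t_d$ run from $t_1=\min J$ to $t_d=\max J+1$ in steps of $h$, the last step possibly shorter. Since $h\ge\max\{1,1/(4\theta_0)\}$, we have $d=O(L)$.

If $h=1$ then $\theta_0>1/4$. If $h\ge2$ then $\theta_0\le1/4$, so that $s\ge1200$, $\sigma\ge s/5$ and $h\le\sigma/120$. By~\eqref{eq:char}, every PBD with standard deviation at least $s/40$ satisfies
\begin{equation}\label{eq:band}
|\phi(\theta)|\le\eps^{10}\qquad\text{for }\theta_0\le|\theta|\le\pi .
\end{equation}

\begin{lemma}\label{lem:grid}
If a PBD $Y$ satisfies $|\Pr[Y\ge t_j]-\Pr[X\ge t_j]|\le3\eta$ for all $j$, then $\dtv(X,Y)=O(\eps)$.
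\end{lemma}

\begin{proof}
Let $G(t)=\Pr[X\ge t]-\Pr[Y\ge t]$ and $g(t)=X(t)-Y(t)=G(t)-G(t+1)$. Both distributions put mass at most $4\eta$ on each side of $J$. So $|G|\le4\eta$ outside $J$, and it suffices to bound $\sum_{t\in J}|g(t)|$. If $h=1$ this sum is at most $6d\eta=O(\eps)$. Assume $h\ge2$.

We first bound the standard deviation $\sigma_Y$ from below. By Chebyshev's inequality, $Y$ gives mass at least $3/4$ to an interval of at most $4\sigma_Y+1$ integers. Move each end outward by less than $h$ to a point where $|G|\le4\eta$. Then~\eqref{eq:char} gives $3/4\le(4\sigma_Y+1+2h)/\sigma+8\eta$, whence $\sigma_Y\ge\sigma/8\ge s/40$. Thus~\eqref{eq:band} holds for both $X$ and $Y$. The Fourier transform of $g$ is $1-e^{-\mathrm i\theta}$ times that of $G$, so Plancherel's identity yields
\begin{equation}\label{eq:g1}
\|g\|_2\le\theta_0\|G\|_2+2\eps^{10}.
\end{equation}

Next we bound $\|G\|_2$. Each of $X,Y$ gives mass at least $1/2$ to $J$. So each has standard deviation at most $2|J|$ by~\eqref{eq:char}, and mean within $3|J|$ of $J$. By~\eqref{eq:bern}, $|G(t)|\le\min\{4\eta,Ce^{-u/(C|J|)}\}$ at distance $u\ge1$ from $J$. Hence $\sum_{t\notin J}G(t)^2=O(\eta^2|J|L)$. For $t\in J$, comparison with the preceding threshold gives $|G(t)|\le3\eta+\sum_{u=1}^{h-1}|g(t-u)|$. Therefore
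\begin{equation}\label{eq:g2}
\|G\|_2\le O\big(\eta\sqrt{|J|L}\big)+h\|g\|_2 .
\end{equation}
We have $h\theta_0\le1/2$ and $\theta_0|J|=O(L)$. Combining~\eqref{eq:g1} and~\eqref{eq:g2},
\[
\sum_{t\in J}|g(t)|\le\sqrt{|J|}\,\|g\|_2=O\big(\theta_0|J|\sqrt L\,\eta+\eps^9\big)=O(\eps).\qedhere
\]
\end{proof}

The next lemma removes $n$ from the cost of {\tt Fit}. Its merging argument is from~\cite{DKSb}.

\begin{lemma}\label{lem:order}
Let $n_-=\max\{0,x_0-\eps^{-13}\}$ and $n_+=\min\{n,x_0+\eps^{-13}\}$. There is a PBD $Z$ of order $n_+-n_-$ with $\dtv(X,n_-+Z)\le\eta/2$.
\end{lemma}

\begin{proof}
Let $\gamma=\eps^{10}$. While two parameters $p,p'$ lie in $(0,\gamma)$, replace them by $p+p'$ and $0$. This keeps the mean, lowers the variance, and moves the distribution by $2pp'$, which is the increase in the sum of squared parameters. The parameters involved stay below $2\gamma$ and sum to at most $2\sigma^2$. So the total movement is at most $4\gamma\sigma^2=O(\eps^8)$. Treat the parameters in $(1-\gamma,1)$ symmetrically.

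Now at most $2\sigma^2/\gamma+2=O(\eps^{-12})$ parameters lie in $(0,1)$. The support is an interval of at most that length containing $\mu$, so it lies in $[n_-,n_+]$. Thus at least $n_-$ parameters equal $1$ and at least $n-n_+$ equal $0$. Removing that many of each gives $Z$.
\end{proof}

\subsection{Listing the tail probabilities.}

\begin{lemma}\label{lem:list}
From the samples one can form a list $\mathcal Y$ of $\exp(O(\sqrt L\log^2L))$ vectors in $[0,1]^d$, all with $y_1=1$ and $y_d=0$, such that with probability at least $1-\delta/4$ some $y\in\mathcal Y$ has $|y_j-\Pr[X\ge t_j]|\le\eta/2$ for all $j$.
\end{lemma}

\begin{proof}
The values $y_1=1$ and $y_d=0$ are accurate to $\eps^{10}$. For $1<j<d$ let $\pi_j=\Pr[X\ge t_j]$, and let $\hat\pi_j$ be its empirical estimate. By~\eqref{eq:bern}, applied to the Binomial variable $m\hat\pi_j$, the bound
\[
|\hat\pi_j-\pi_j|\le\eps\sqrt{\pi_j(1-\pi_j)}+\eps^2
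\]
fails with probability at most $2e^{-m\eps^2/2}\le\delta/(4d)$. Suppose it holds for every $j$.

Call $j$ \emph{central} if $|t_j-x_0|\le Cs\log L$. There are $O(1+(s/h)\log L)=O(\sqrt L\log L)$ central indices. For any other $j$, \eqref{eq:bern} gives $\pi_j(1-\pi_j)\le1/(64L^4)$, so $|\hat\pi_j-\pi_j|\le\eta/4$. For these $j$, let $y_j$ be the multiple of $\eta/2$ nearest to $\hat\pi_j$. For central $j$, let $y_j$ range over the $O(L^2)$ multiples of $\eta/2$ in $[0,1]$ within $2\eps$ of $\hat\pi_j$. The list of all combinations has the stated properties.
\end{proof}

\subsection{Choosing a hypothesis.}

The usual bound for a tournament among the candidates is $O(\log|\mathcal Y|/\eps^2)$ samples, which is slightly too large. We compare the candidates with a non-proper estimate instead. The idea of reaching the optimal sample size by a smooth frequency cutoff is due to~\cite{DKSa}. We give a version with additive dependence on $\log(1/\delta)$.

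\begin{lemma}\label{lem:smooth}
From the empirical frequencies on $J$ one can compute, in $|J|\,L^{O(1)}$ bit operations, a function $H:J\to\mathbb R$ such that $\sum_{t\in J}|H(t)-X(t)|=O(\eps)$ with probability at least $1-\delta/4$.
\end{lemma}

\begin{proof}
If $h=1$, let $K$ be the unit mass at $0$. Otherwise let
\[
K(0)=\frac{3\theta_0}{2\pi},\qquad K(u)=\frac{\cos\theta_0u-\cos2\theta_0u}{\pi\theta_0u^2}\quad(u\in\mathbb Z\setminus\{0\}).
\]
The Fourier transform of this kernel is $1$ for $|\theta|\le\theta_0$, is $0$ for $2\theta_0\le|\theta|\le\pi$, and is linear in between. Also $|K(u)|=O(\min\{\theta_0,1/(\theta_0u^2)\})$. Since $s\theta_0\ge1$, in both cases
\[
\sum_u|K(u)|=O(1),\qquad \sum_uK(u)^2(1+u^2/s^2)=O(\theta_0).
\]
For samples $Z_1,\dots,Z_m$, put $H(t)=\frac1m\sum_{i:Z_i\in J}K(t-Z_i)$. One fast convolution with $O(L)$ bits of precision computes $H$ on $J$ to total error $\eps$.

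By~\eqref{eq:band} and $\Pr[X\notin J]\le\eps^{10}$, we have $|\E H(t)-X(t)|=O(\eps^{10})$ for every $t$. So the total bias on $J$ is $O(\eps)$. Let $w(t)=1+(t-\mu)^2/s^2$. Then $\sum_t1/w(t)=O(s)$, and
\[
\sum_tw(t)\Var[H(t)]\le\frac1m\sum_uK(u)^2\,\E[w(X+u)]=\frac1m\sum_uK(u)^2\Big(1+\frac{\sigma^2+u^2}{s^2}\Big)=O(\theta_0/m).
\]
By Cauchy--Schwarz, $\sum_{t\in J}|H(t)-\E H(t)|$ has expectation $O(\sqrt{s\theta_0/m})=O(\eps)$. Changing one sample changes this sum by $O(1/m)$. By McDiarmid's inequality it exceeds its expectation by $\eps$ with probability at most $e^{-\Omega(m\eps^2)}\le\delta/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}

Lemma~\ref{lem:heavy} covers the case $s>8/\eps$. Otherwise, suppose that~\eqref{eq:scale} and the conclusions of Lemmas~\ref{lem:list} and~\ref{lem:smooth} hold, and let $y$ be the accurate vector in $\mathcal Y$. The PBD $Z$ of Lemma~\ref{lem:order} satisfies the constraints passed to {\tt Fit} for this $y$. So with probability at least $1-\delta/4$, one of the runs yields a candidate whose tails at the thresholds are within $2\eta$ of $y$, and hence within $3\eta$ of those of $X$. By Lemma~\ref{lem:grid} this candidate is $O(\eps)$-close to $X$.

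The triangle inequality now gives $\sum_{t\in J}|\hat X(t)-X(t)|=O(\eps)$ for the selected candidate $\hat X$. In particular $\Pr[\hat X\notin J]=O(\eps)$, so $\dtv(X,\hat X)=O(\eps)$. The total failure probability is at most $\delta$, and $\hat X$ has at most $d+4=O(L)$ distinct parameters.

Steps 1 and 2 take $O(m)$ word operations, as does computing the empirical frequencies and tails. Each call to {\tt Fit} has order at most $2\eps^{-13}$, $d=O(L)$ and $W\le|J|$. It therefore costs $|J|\exp(O(\sqrt L\log L))$ bit operations. Each candidate can be evaluated on $J$, before shifting, in $|J|L^{O(1)}$ bit operations by Lemma~\ref{lem:eval} of Appendix~\ref{app:eval}. Thus Steps 3--5 cost
\[
|J|\cdot\exp\big(O(\sqrt L\log^2L)\big)\cdot\log(1/\delta)=(1/\eps)^{1+o(1)}\log(1/\delta)=O(m).
\]
This proves Theorem~\ref{thm:main}.\qed

\section{Fitting a PBD to tail constraints}\label{sec:fit}

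In this section we prove Theorem~\ref{thm:fit}. For $q\in[0,1]^n$ let $T_t(q)=\Pr[\PBD(q)\ge t]$. We set $q_0=1$ and $q_{n+1}=0$, and call the numbers $x_i(q)=q_i-q_{i+1}$, $0\le i\le n$, the \emph{gaps} of $q$. The \emph{chamber} is the set of $q$ whose gaps are all positive. From here on, $\poly$ denotes a polynomial in $d$ and $\log(n/\eta)$.

\subsection{Total positivity of the tail probabilities.}

For $I\subseteq\{1,\dots,n\}$, let $X_{-I}$ be the PBD with parameters $(q_i)_{i\notin I}$.

\begin{lemma}\label{lem:minor}
Let $1\le u_1<\dots<u_k\le n$ and $I=\{i_1<\dots<i_k\}$. Then
\begin{equation}\label{eq:minor}
\det\Big[\frac{\partial T_{u_j}}{\partial q_{i_l}}\Big]_{j,l=1}^k=D_I(q)\prod_{l<l'}(q_{i_l}-q_{i_{l'}}),
\qquad\text{where } D_I(q)=\det\big[X_{-I}(u_j-a)\big]_{j,a=1}^k .
\end{equation}
Consider $k$ independent walks started at $1,\dots,k$, each taking one $\mathrm{Bernoulli}(q_i)$ step for every $i\notin I$. Then $D_I(q)$ is the probability that they never meet and end at $u_1,\dots,u_k$. In the chamber, the minor~\eqref{eq:minor} is positive.
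\end{lemma}

\begin{proof}
We have
\[
\frac{\partial T_u}{\partial q_{i_l}}=X_{-\{i_l\}}(u-1)=\sum_{a=1}^kX_{-I}(u-a)\,V_{al},
\]
where $V_{al}$ is the coefficient of $z^{a-1}$ in $\prod_{l'\ne l}(1+q_{i_{l'}}(z-1))$. Passing to powers of $z-1$ is a unitriangular change of basis. It replaces $V_{al}$ by the elementary symmetric polynomial $e_{a-1}((q_{i_{l'}})_{l'\ne l})$. The determinant of that matrix is the Vandermonde product, which proves~\eqref{eq:minor}.

Walks with steps in $\{0,1\}$ cannot change order without meeting. So the description of $D_I$ is the Karlin--McGregor formula~\cite{KM}. Finally, $0\le u_1-1\le\dots\le u_k-k\le n-k$. Letting walk $j$ move up in exactly its first $u_j-j$ steps realizes the event, so $D_I>0$ in the chamber.
\end{proof}

By multilinearity, all minors stay positive if we group the columns of the Jacobian into disjoint intervals and replace each group by a nonzero nonnegative combination of its columns. We use this repeatedly. Its first consequence compares two PBDs that may be far apart.

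\begin{lemma}\label{lem:cross}
Let $p\ne q$ lie in the chamber, and let $\Delta=p-q$. Partition $\{1,\dots,n\}$ into consecutive intervals $E_1,\dots,E_k$ with alternating signs $\xi_1,\dots,\xi_k\in\{\pm1\}$, so that $\xi_l\Delta$ is nonnegative and not identically zero on $E_l$. Then for any $1\le u_1<\dots<u_k\le n$ there is a $j$ with $\xi_j\big(T_{u_j}(p)-T_{u_j}(q)\big)>0$.
\end{lemma}

\begin{proof}
For $z\in[0,1]^k$ define $q(z)_i=q_i+z_l\Delta_i$ for $i\in E_l$. We claim that every gap of $q(z)$ lies between the corresponding gaps of $q$ and $p$. This is clear for the two end gaps and for gaps inside a block. The gap between $E_l$ and $E_{l+1}$ is $x_i(q)+z_l\Delta_i-z_{l+1}\Delta_{i+1}$. Here $\Delta_i$ and $-\Delta_{i+1}$ have the same weak sign, so the claim holds again. Thus $q(z)$ is in the chamber for all $z$.

Let $F_j(z)=\xi_jT_{u_j}(q(z))$. Then $\partial F_j/\partial z_l=\xi_j\xi_l\sum_{i\in E_l}|\Delta_i|\,\partial T_{u_j}/\partial q_i$. The signs cancel in principal minors, so these are positive by Lemma~\ref{lem:minor}. Lemma~\ref{lem:gn} rules out $F(1,\dots,1)\le F(0,\dots,0)$.
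\end{proof}

\subsection{A curved polytope.}\label{sec:polytope}

Consider a feasible instance of Theorem~\ref{thm:fit}. Discard $t_1$ if it is $0$ and $t_d$ if it is $n+1$, since their conditions then hold automatically. Let $\tau=\eta/(8(n+1)^2)$, and let $\Sigma$ be the simplex defined by the $n+1$ \emph{gap constraints} $x_i(q)-\tau\ge0$. For each threshold choose \emph{levels}
\[
a_j\in[\alpha_j-\eta/2,\ \alpha_j-\eta/4],\qquad b_j\in[\beta_j+\eta/4,\ \beta_j+\eta/2],
\]
independently and uniformly from grids of mesh at most $\kappa$, where $\kappa$ is given by the next lemma. The \emph{level constraints} are $T_{t_j}(q)-a_j\ge0$ and $b_j-T_{t_j}(q)\ge0$. The left side of a constraint is its \emph{slack}, and the constraint is \emph{tight} if its slack is zero.

Some $p^\circ\in\Sigma$ satisfies all level constraints strictly. Indeed, sort the parameters $p$ of a feasible PBD in decreasing order, and put $p_i^\circ=(1-(n+1)\tau)p_i+(n+1-i)\tau$. This moves the distribution by at most $n(n+1)\tau\le\eta/8$.

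\begin{lemma}\label{lem:generic}
For a suitable $\kappa=2^{-\poly}$, the following holds with probability at least $9/10$. Every level is at distance at least $\kappa$ from $0$ and from $1$, and at every $q\in\Sigma$ at most $n$ slacks have absolute value at most $\kappa$.
\end{lemma}

\begin{proof}
By coupling, it suffices to prove this for continuous uniform levels with $2\kappa$ in place of $\kappa$. The first condition fails with probability $O(d\kappa/\eta)$.

Suppose $n+1$ slacks have absolute value at most $2\kappa$ at $q\in\Sigma$. They are not all gap constraints, since the gaps sum to $1$. So they consist of $n-k$ gap constraints and $k+1$ level constraints at distinct thresholds, with $0\le k<d$. Single out the first of the other $k+1$ gaps. For every gap except this one, round $x_i-\tau$ down to a multiple of $3\kappa$, and let the exceptional gap absorb the difference. The $n-k$ chosen gaps become tight, so the result is one of at most $\kappa^{-k}$ points that do not depend on the levels.

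Each parameter moves by at most $3n\kappa$, so each tail moves by at most $3n^2\kappa$. Hence each of the $k+1$ levels is within $5n^2\kappa$ of the corresponding tail of the rounded point. A union bound shows that this has probability at most
\[
\sum_{k<d}\big(2d(n+1)\big)^{k+1}\kappa^{-k}\big(40n^2\kappa/\eta\big)^{k+1}\le\kappa d\big(80d(n+1)^3/\eta\big)^d .
\]
So we may take $\kappa=(\eta/(nd))^{Cd}$.
\end{proof}

We assume the conclusion of Lemma~\ref{lem:generic} from now on. Let $A$ be a set of thresholds that contains $t_1$ and $t_d$ unless they were discarded. Let $\cP_A$ be the set of $q\in\Sigma$ that satisfy the level constraints of the thresholds in $A$. For $q\in\cP_A$, $\PBD(q)$ gives mass at least $1/2$ to $[t_1,t_d)$ and has variance at most $n/4$. So by~\eqref{eq:char},
\begin{equation}\label{eq:var}
\text{the standard deviation of $\PBD(q)$ is at most $2W$ for all }q\in\cP_A .
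\end{equation}

\paragraph{Vertices.} A \emph{vertex} is a point $q\in\cP_A$ at which exactly $n$ constraints of $\cP_A$ are tight. Its \emph{basis} $\cB(q)$ is the set of the other constraints. Every basis has $B=2|A|+1$ elements. If $k$ level constraints are tight, then $k+1$ gaps are not. These gaps cut $\{0,\dots,n+1\}$ into consecutive \emph{clusters} $C_0,\dots,C_{k+1}$, on each of which the $q_i$ form a progression with difference $\tau$. The first and last clusters are pinned at $1$ and $0$. The others are \emph{free}, and we use their largest parameters as coordinates.

\paragraph{Edges.} Release one tight constraint at a vertex and keep the other $n-1$ tight. Suppose that $k$ of the retained constraints are level constraints. Then the retained gap constraints leave $k+1$ free clusters, with coordinates $w_1,\dots,w_{k+1}$. Consider the $k\times(k+1)$ Jacobian of the retained tails with respect to $w$. Let $M_c$ be its minor without column $c$, with $M_1=1$ if $k=0$. By Lemma~\ref{lem:minor}, $M_c>0$ in the chamber. The flow
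\begin{equation}\label{eq:flow}
\dot w_c=\pm(-1)^cM_c(w)\qquad(1\le c\le k+1)
\end{equation}
preserves the retained constraints. Adjacent free clusters move in opposite directions, so every gap between two clusters is strictly monotone. Every other tail $T_t$, $1\le t\le n$, is strictly monotone too, since its derivative is a fixed sign times a minor of order $k+1$. The directions of all these changes depend only on the ordering of the clusters and thresholds.

Choose the sign in~\eqref{eq:flow} so that the released slack increases. The speed is bounded below on the compact set $\Sigma$, so there is a first time at which another constraint becomes tight. By Lemma~\ref{lem:generic} the point reached is a vertex. We call the path an \emph{edge} and the move a \emph{pivot}.

We store a vertex as its basis together with its cluster coordinates to $\poly$ bits. The following lemma is proved in Appendix~\ref{app:edge}.

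\begin{lemma}\label{lem:pivot}
A pivot can be carried out, with the new basis identified exactly, in $W\cdot\poly$ bit operations. The same holds if the motion is also required to stop when $T_{t_j}$ reaches $a_j$ or $b_j$, for one given $t_j\notin A$.
\end{lemma}

\subsection{Local optima are global.}

Fix a threshold $t\notin A$ and a sign $\omega\in\{\pm1\}$, and consider maximizing $\omega T_t$ over $\cP_A$. A tight constraint at a vertex is \emph{improving} if the objective increases along the edge that releases it.

\begin{lemma}\label{lem:local}
Let $q$ be a vertex of $\cP_A$.
\begin{enumerate}
\item[(i)] The improving constraints at $q$ can be read off from $\cB(q)$. Within each cluster, either all tight gap constraints are improving or none is.
\item[(ii)] If $p\in\cP_A$, $p\ne q$ and $\omega T_t(p)\ge\omega T_t(q)$, then some constraint that is improving at $q$ is not tight at $p$.
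\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $k$ level constraints are tight at $q$. List their thresholds together with $t$ as $u_1<\dots<u_{k+1}$, where $t=u_r$. For every integer $j$ put $\chi_j=\omega(-1)^{j-r}$. Part (i) follows from two rules.

\smallskip\noindent\emph{Rule 1: a gap constraint inside $C_c$ is improving if and only if $\chi_c=+1$.}
After its release there are $k+1$ free clusters. The Jacobian of $T_{u_1},\dots,T_{u_{k+1}}$ is then square with all minors positive, so its inverse has a checkerboard sign pattern. Consider the direction $v$ that increases $\omega T_{u_r}$ and fixes the other tails. Its entry $v_l$ has sign $\chi_l$. The released gap changes at rate $v_c-v_{c+1}$, where $v_0=v_{k+2}=0$, and this rate has sign $\chi_c$.

\smallskip\noindent\emph{Rule 2: the level constraint at $u_j$ is improving if and only if its release decreases $\chi_jT_{u_j}$.}
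Now the Jacobian is $(k+1)\times k$. Its cofactors give a left null vector $\lambda$ in which $\lambda_l$ has sign $\chi_l$. Along the edge $\lambda_j\dot T_{u_j}+\lambda_r\dot T_{u_r}=0$, which gives the rule.

\smallskip
For (ii), suppose that every improving constraint is tight at $p$. Then
\begin{equation}\label{eq:signs}
\chi_j\big(T_{u_j}(p)-T_{u_j}(q)\big)\ge0\qquad(1\le j\le k+1).
\end{equation}
For $j=r$ this is the hypothesis. For an improving level constraint the difference is zero. For any other, it follows from Rule 2 and $p\in\cP_A$.

Let $\Delta=p-q$, with $\Delta_0=\Delta_{n+1}=0$. Inside a cluster, $\Delta_i-\Delta_{i+1}=x_i(p)-\tau\ge0$. So $\Delta$ is nonincreasing on every cluster, and by Rule 1 it is constant on $C_c$ when $\chi_c=+1$. Label each $i\in C_c$ having $\Delta_i\ne0$ by the unique $j\in\{c,c+1\}$ for which $\Delta_i$ has sign $-\chi_j$.

The labels are nondecreasing in $i$. Indeed, both signs can occur in $C_c$ only if $\chi_c=-1$, and then the positive entries come first and get label $c$. The label $0$ does not occur: since $\Delta\le0$ on $C_0$, it would need $\chi_0=+1$, which forces $\Delta=0$ on $C_0$. Likewise $\Delta\ge0$ on $C_{k+1}$, so the label $k+2$ would need $\chi_{k+1}=+1$, which forces $\Delta=0$ there.

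Partition the indices into sign blocks as in Lemma~\ref{lem:cross}, and pick one label from each block. Consecutive picks have opposite parity, so they form a strictly increasing sequence in $\{1,\dots,k+1\}$. Applying Lemma~\ref{lem:cross} to the corresponding thresholds gives a $j$ with $-\chi_j(T_{u_j}(p)-T_{u_j}(q))>0$. This contradicts~\eqref{eq:signs}.
\end{proof}

For a set $S$ of constraints, let the \emph{face} $F_S$ consist of the points of $\cP_A$ at which all constraints outside $S$ are tight. By (ii), a vertex of $F_S$ with no improving constraint in $S$ is the unique maximizer on $F_S$. Taking $S=\cB(q)$ shows that a vertex is determined by its basis. In particular there are finitely many vertices.

\subsection{Reaching the optimum in few pivots.}

Figure~\ref{fig:max} shows the optimization procedure. The routine {\tt Solve} is that of~\cite{MSW}; see also~\cite{Kal}. We cannot afford to run it on all $n+1$ gap constraints. So {\tt Maximize} grows a small working set in the manner of Clarkson~\cite{Cla}, with bisection in place of random sampling.

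\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
{\tt Solve}$(S,q)$, where $q$ is a vertex with $\cB(q)\subseteq S$
\begin{enumerate}
\item If $S=\cB(q)$, return $q$.
\item Choose $f\in S\setminus\cB(q)$ uniformly at random, and let $q'={}${\tt Solve}$(S\setminus\{f\},q)$.
\item If $f$ is not improving at $q'$, return $q'$. Otherwise release $f$, pivot to $q''$, and return {\tt Solve}$(S,q'')$.
\end{enumerate}
{\tt Maximize}$(q)$
\begin{enumerate}
\item Let $S$ consist of $\cB(q)$ and all level constraints of $\cP_A$.
\item Replace $q$ by {\tt Solve}$(S,q)$. If $q$ has no improving constraint, return $q$.
\item From each cluster that has improving gap constraints, add the middle one to $S$. Go to Step 2.
\end{enumerate}
\end{minipage}}
\caption{Maximizing $\omega T_t$ over $\cP_A$.}\label{fig:max}
\end{figure}

\begin{lemma}\label{lem:count}
{\tt Maximize} follows a path of improving edges to the maximizer of $\omega T_t$ on $\cP_A$. The expected number of pivots and of other operations is $(d\log(n/\eta))^{O(\sqrt d)}$.
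\end{lemma}

\begin{proof}
We first analyze {\tt Solve}, using the argument of~\cite{MSW}. Every pivot starts at the current vertex and increases the objective, so the routine terminates. By induction it returns a vertex of $F_S$ with no improving constraint in $S$. This is the maximizer $q^*$ on $F_S$.

Call a constraint \emph{enforced} in the call $(S,q)$ if it lies in the basis of every vertex of $F_S$ that is at least as good as $q$. Enforced constraints stay enforced in both recursive calls. Let $N(u,k)-1$ be the largest expected number of pivots in a call with $|S|=B+u$ and at least $B-k$ enforced constraints. Then $N(0,k)=1$.

Step 3 pivots only if $f\in\cB(q^*)$, since otherwise $q'=q^*$. The set $\cB(q^*)\setminus\cB(q)$ has at most $\min\{u,k\}$ elements. List them as $f_1,f_2,\dots$ in nondecreasing order of the optimum on $F_{S\setminus\{f_i\}}$. If $f=f_i$, then $q''$ is strictly better than the first $i$ of these optima. So $f_1,\dots,f_i$ become enforced in the call $(S,q'')$. Hence
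\[
N(u,k)\le N(u-1,k)+\frac1u\sum_{i=1}^{\min\{u,k\}}N(u,k-i).
\]
In particular $N(u,0)=1$ and $N(u,k)\le N(u-1,k)+N(u,k-1)$. So $N(u,k)\le\binom{u+k}{u}\le(B+1)^u$ for $k\le B$. Let $a=\lceil\sqrt B\,\rceil$. For $u\ge a$, induction gives
\[
N(u,k)\le(B+1)^a\binom ua\Big(1+\frac1a\Big)^k,
\]
because $\sum_{i\ge1}(1+1/a)^{-i}=a$ and $\binom{u-1}{a}+\frac au\binom ua=\binom ua$. Thus {\tt Solve} makes $(|S|+1)^{O(\sqrt B)}$ pivots in expectation. The number of recursive calls is at most $|S|+1$ times one more than the number of pivots.

Now let $q^*$ be the maximizer on all of $\cP_A$. It is a vertex, so at most $d+1$ of its gaps are not tight. Suppose Step 2 of {\tt Maximize} produces $q\ne q^*$. By Lemma~\ref{lem:local}(ii), some improving constraint is not tight at $q^*$. It lies outside $S$, so it is a gap constraint, say with index $i$. All gap constraints of its cluster are improving, so they form a maximal run of consecutive indices outside $S$. Step 3 either adds $i$ to $S$ or at least halves the run containing $i$. Therefore there are $O(d\log(n+1))$ rounds, and $|S|=O(d^2\log(n+1))$ throughout. Since $B\le2d+1$, the lemma follows.
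\end{proof}

\subsection{Proof of Theorem~\ref{thm:fit}.}

The algorithm {\tt Fit} chooses the levels and then imposes the thresholds one at a time. Initially $A$ consists of those of $t_1,t_d$ that were not discarded. Let $q$ be the point of $\Sigma$ at which every gap except $x_{t_1}$ is tight. Its PBD is within $n^2\tau\le\eta/8$ of the point mass at $t_1$. So it satisfies the level constraints of $A$ strictly, and it is a vertex of $\cP_A$.

Given a vertex $q$ of $\cP_A$, take a threshold $t_j\notin A$. By Lemma~\ref{lem:generic}, $T_{t_j}(q)$ is neither $a_j$ nor $b_j$. If it lies between them, $q$ is already a vertex of $\cP_{A\cup\{t_j\}}$. If $T_{t_j}(q)<a_j$, run {\tt Maximize} with objective $T_{t_j}$. Since $T_{t_j}(p^\circ)>a_j$, its path reaches the level $a_j$, and we stop at that moment. At this point $n-1$ old constraints and one new constraint are tight, so by Lemma~\ref{lem:generic} it is a vertex of $\cP_{A\cup\{t_j\}}$. The case $T_{t_j}(q)>b_j$ is symmetric.

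When all thresholds have been imposed, every tail is within $\eta/2$ of its interval, and there are at most $d+2$ clusters. Replace the parameters of each cluster by one of them, rounded to $O(\log(n/\eta))$ bits. This moves the distribution by at most $\eta/4$. Output the result.

By Lemmas~\ref{lem:pivot} and~\ref{lem:count}, the expected cost is at most $W(d\log(n/\eta))^{O(\sqrt d)}$, given the conclusion of Lemma~\ref{lem:generic}. Output ``fail'' if no output of the required form has appeared after ten times this bound. Then the time bound holds on every input, and feasible inputs succeed with probability at least $4/5$.\qed

\section{Conclusion and open problems}

For PBDs, requiring a proper hypothesis costs only a constant factor in samples and in time. Our bounds are asymptotic, and we have not tried to make the algorithm practical. It would be interesting to solve the problem of Theorem~\ref{thm:fit} in time polynomial in $d$ and $\log(n/\eta)$. Another question is whether a polynomial-time proper learner can achieve error $O(\mathrm{opt})+\eps$ when the target is only $\mathrm{opt}$-close to a PBD. Finally, our argument uses the linear order of the parameters in an essential way. Sums of independent variables with three or more values seem to call for a different idea.

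\appendix

\section{Efficient evaluation of tail probabilities}\label{app:eval}

\begin{lemma}\label{lem:eval}
Suppose the entries of $q\in[0,1]^n$ are given as a list of rational arithmetic progressions, each with difference between $0$ and $1/(8n^2)$. Then $T_t(q)$ can be computed to within $2^{-b}$ in time polynomial in $b$, $\log n$ and the bit length of the list.
\end{lemma}

\begin{proof}
The mean $\mu$ and variance $\sigma^2$ have closed forms. By~\eqref{eq:bern}, an interval $Q$ of $N=\Theta(b(\sigma+1))$ integers around $\mu$, with $N$ odd, carries all but $2^{-b-2}$ of the mass. By Fourier inversion modulo $N$, $T_t(q)$ is within $2^{-b-2}$ of
\[
\sum_{|\xi|<N/2}\phi(2\pi\xi/N)\cdot\frac1N\sum_{u\in Q,\ u\ge t}e^{-2\pi\mathrm i\xi u/N}.
\]
The inner sum is geometric. By~\eqref{eq:char}, the term with index $\xi$ has modulus at most $e^{-8\sigma^2\xi^2/N^2}$. If $\sigma\le1$ there are only $O(b)$ terms. Otherwise the terms with $|\xi|>Cb^2$ contribute at most $2^{-b-2}$ in total.

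It remains to evaluate $\phi(\theta)$. A progression of length $\ell$ contributes a factor
\[
\prod_{i=0}^{\ell-1}(y+iz)=\sum_{r=0}^{\ell}y^{\ell-r}z^r\,e_r(0,1,\dots,\ell-1),\qquad\text{where } |y|\le1,\ |z|\le\frac1{4n^2}.
\]
Since $e_r(0,\dots,\ell-1)\le(n^2/2)^r$, term $r$ has modulus at most $8^{-r}$. So polynomially many terms suffice. The $e_r$ follow from the power sums of $0,\dots,\ell-1$ by Newton's identities, and those sums are given by Faulhaber's formula. The powers of $y$ are computed by repeated squaring with $O(\log n)$ guard bits.
\end{proof}

\section{Following an edge: Proof of Lemma~\ref{lem:pivot}}\label{app:edge}

We first show that the relevant minors are at least $2^{-\poly}$, so that $\poly$ bits of precision suffice. We then show that they vary slowly, which allows long steps along an edge.

\subsection{A lower bound on the minors.}

Write $s_\lambda$ for the Schur polynomial in $N$ variables and $\mathbf 1$ for the all-ones vector. We use a theorem of Sra~\cite{Sra}: if $\nu$ and $\lambda$ are partitions of the same integer into at most $N$ parts, and $\lambda$ dominates $\nu$, then
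\[
s_\nu(r)/s_\nu(\mathbf 1)\le s_\lambda(r)/s_\lambda(\mathbf 1)\qquad\text{for all } r\in[0,\infty)^N .
\]

\begin{claim}\label{cl:lower}
There is $\zeta=2^{-\poly}$ with the following property. Let $q\in\Sigma$ and $k\le d$, and suppose $T_{u_j}(q)\in[\kappa/2,1-\kappa/2]$ for thresholds $u_1<\dots<u_k$. Then for every $I$ of size $k$, both $D_I(q)$ and the minor~\eqref{eq:minor} are at least $\zeta$.
\end{claim}

\begin{proof}
The Vandermonde factor is at least $\tau^{k^2}$, so it suffices to bound $D_I$. Let $N=n-k$. If $N=0$ then $D_I=1$, so assume $N\ge1$. Put $r=(q_i/(1-q_i))_{i\notin I}$, so that $X_{-I}(a)=e_a(r)\prod_{i\notin I}(1-q_i)$. Let $\lambda$ be the partition whose columns have lengths $u_k-k,\dots,u_1-1$, and let $P=\prod_je_{u_j-j}$. The dual Jacobi--Trudi identity gives
\[
\frac{D_I(q)}{\prod_jX_{-I}(u_j-j)}=\frac{s_\lambda(r)}{P(r)} .
\]
The polynomial $P$ is a nonnegative combination of the $s_\nu$ with $\nu$ dominated by $\lambda$~\cite[Chapter I]{Mac}. By Sra's theorem, the ratio above is therefore at least
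\[
\frac{s_\lambda(\mathbf 1)}{P(\mathbf 1)}=\det\left[\binom N{u_j-a}\Big/\binom N{u_j-j}\right]_{j,a=1}^k>0 .
\]
With $v=u_j-j$, the entries of row $j$ have the common denominator
\[
(v+1)\cdots(v+j-1)\cdot(N-v+1)\cdots(N-v+k-j)\le n^k .
\]
So this positive rational number is at least $n^{-k^2}$.

It remains to bound $X_{-I}(u_j-j)$. Each side of the threshold $u_j$ has mass at least $\kappa/2$ under $\PBD(q)$. By unimodality, one of the points $u_j-1,u_j$ has mass at least $\kappa/(2n)$. Hence $X_{-I}(a)\ge\kappa/(2n)$ for some $a\in[u_j-1-k,u_j]$. Within the support of $X_{-I}$, adjacent probabilities differ by a factor of at most $n/\tau$. This follows from $e_{a+1}(r)\le e_1(r)e_a(r)$ and the same inequality for the reciprocals of the $r_i$. Thus $X_{-I}(u_j-j)\ge(\kappa/(2n))(\tau/n)^k$.
\end{proof}

On an edge, the retained tails equal levels, which lie in $[\kappa,1-\kappa]$ by Lemma~\ref{lem:generic}. So $M_c\ge\zeta$ along every edge. For the same reason, at a vertex the Jacobian of the tight tails with respect to the free clusters has determinant at least $\zeta$.

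\subsection{Stability of the minors.}

Let $\Lambda=20\ln(4e/\zeta)$ and $\rho=1/(20\Lambda d^2W)$. Note that $1/\rho=W\cdot\poly$.

\begin{claim}\label{cl:stable}
Let $w$ be a point of an edge, and let $g_l$ be the smaller of the two gaps bordering the free cluster $l$. If a complex vector $w'$ satisfies $|w'_l-w_l|\le\rho g_l$ for all $l$, then $|M_c(w')/M_c(w)-1|\le1/2$ for all $c$.
\end{claim}

\begin{proof}
Let $q,q'$ be the corresponding parameter vectors. Then $|q_i'-q_i|\le\rho\min\{q_i,1-q_i\}$. The polynomial $M_c$ is a sum of minors~\eqref{eq:minor}, in which $I$ takes one index from each free cluster other than $c$. These are positive at $q$, so it suffices to prove the bound for each of them. Each Vandermonde factor has relative change at most $2\rho$. Their product therefore has relative change at most $e^{\rho d^2}-1<0.06$.

Let $\mathcal E$ be the event of Lemma~\ref{lem:minor} under the parameters $q$, so that $\Pr[\mathcal E]=D_I(q)\ge\zeta$. To step $i$ of each walk attach a variable $\xi$, equal to $(q'_i-q_i)/q_i$ if the walk moves up and to $-(q'_i-q_i)/(1-q_i)$ otherwise. Let $Z=\sum\log(1+\xi)$, summed over all steps of all walks. Expanding $D_I$ as a sum over paths gives
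\[
D_I(q')/D_I(q)=\E[e^Z\mid\mathcal E].
\]
The variables $\xi$ are independent, with $\E\xi=0$, $|\xi|\le\rho$ and $\E|\xi|^2\le4\rho^2q_i(1-q_i)$. By~\eqref{eq:var}, $\sum\E|\xi|^2\le16d\rho^2W^2$.

Let $y$ be any of $\pm\mathrm{Re}\log(1+\xi)$ and $\pm\mathrm{Im}\log(1+\xi)$. Then $|y|\le2|\xi|$, $|\E y|\le\E|\xi|^2$ and $|2\Lambda y|\le1$. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get $\E e^{2\Lambda y}\le\exp(18\Lambda^2\E|\xi|^2)$. Since $|Z|\le2\max\{|\mathrm{Re}\,Z|,|\mathrm{Im}\,Z|\}$, it follows that
\[
\E e^{\Lambda|Z|}\le4\exp(288\Lambda^2d\rho^2W^2)\le4e .
\]
By Jensen's inequality, $\E[e^{|Z|}\mid\mathcal E]\le(4e/\zeta)^{1/\Lambda}=e^{1/20}$. As $|e^Z-1|\le e^{|Z|}-1$, the relative change of $D_I$ is also below $0.06$. The claim follows.
\end{proof}

\subsection{Tracing the edge.}

\paragraph{Refining a point.} In cluster coordinates, the first and second partial derivatives of the tails are at most $n^2$ in absolute value. Lemma~\ref{lem:eval} evaluates the tails, and finite differences then evaluate their derivatives. Consider a square system of at most $d$ tail equations, and a solution at which all gaps are at least $\tau/2$ and the Jacobian determinant is at least $\zeta/2$. By Cramer's rule the inverse Jacobian has norm at most $2^{\poly}$. So there is $r_0=2^{-\poly}$ such that Newton's method converges to this solution from any point within distance $r_0$ in the maximum norm. It gives $b$ bits in time polynomial in $b$, $d$ and $\log(n/\eta)$.

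We apply this to vertices, and to points of the curve~\eqref{eq:flow} at which one coordinate has a prescribed rational value. Every point we visit is of one of these two kinds. It is thus defined exactly and available to any precision, and errors do not accumulate.

\paragraph{One step.} Let $w$ be the current point of the edge. Choose $c$ for which $M_c(w)/g_c$ is at least half of its largest value, and use $z=w_c$ as the parameter of the curve. The curve $\Gamma(z)$ solves
\[
d\Gamma_l/dz=(-1)^{l-c}M_l(\Gamma)/M_c(\Gamma).
\]
On the polydisc of Claim~\ref{cl:stable}, the right side is holomorphic and has modulus at most $6g_l/g_c$. By Picard iteration, $\Gamma$ extends holomorphically to the disc of radius $R=\rho g_c/6$ about $w_c$, and stays in the polydisc. For real $z$ in this disc, $\Gamma(z)$ is real, has all gaps at least $\tau/2$, and has $M_c\ge\zeta/2$. In particular, the monotonicity statements of Section~\ref{sec:polytope} hold there, even beyond the end of the edge.

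We can compute $\Gamma(z)$ in $\poly$ time for any rational $z$ of $\poly$ bits with $|z-w_c|\le R/4$, as follows. Let $b=\lceil\log_2(2/r_0)\rceil$. Take $b+1$ rational nodes with spacing $2^{-\poly}$ within distance $\min\{R/20,r_0\tau/12\}$ of $w_c$. Since $|\Gamma_l'|\le6/\tau$, Newton's method started from $w$ computes $\Gamma$ at every node. Now evaluate the interpolating polynomial at $z$. Hermite's error formula on the circle of radius $0.9R$, where $|\Gamma_l|\le2$, bounds the error by
\[
2\cdot\frac{0.9}{0.65}\Big(\frac{0.3}{0.85}\Big)^{b+1}\le2^{-b}\le r_0/2 .
\]
The Lagrange coefficients are at most $2^{\poly}$, so $\poly$ bits at the nodes suffice. Newton's method then refines the result.

\paragraph{Finding the endpoint.} If there is an additional stopping level, treat it as one more constraint, oriented so that its slack is positive at the start. We know which slacks decrease along the edge. Let $\psi$ be their minimum. At the starting vertex $\psi>\kappa$, by Lemma~\ref{lem:generic}. Put
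\[
\gamma=\min\big\{\kappa/8,\ r_0\zeta/(8(dn)^d)\big\},
\]
and let $\tilde\psi$ be the value of $\psi$ obtained by computing each slack to within $\gamma/2$.

Choose a rational $z$ ahead of $w_c$ at a distance between $R/8$ and $R/4$. If $\tilde\psi>3\gamma$ at $\Gamma(z)$, this point is still on the edge; move there and repeat. Otherwise, find a point $w'$ of this arc with $\tilde\psi\in[\gamma,3\gamma]$. Either $\Gamma(z)$ is such a point, or we use bisection. The bisection ends within $\poly$ rounds, because $\psi$ is $2^{\poly}$-Lipschitz in $z$ and differs by at least $\gamma$ between the two ends of the bracket.

The point $w'$ is on the edge, and we know a decreasing slack that is at most $4\gamma\le\kappa/2$ there. This slack stays in $[0,4\gamma]$ on the rest of the edge. By Lemma~\ref{lem:generic}, its constraint must be the one that becomes tight at the endpoint. This identifies the new basis.

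On the rest of the edge, this slack decreases at rate at least $\zeta$ under~\eqref{eq:flow}. For a gap, the rate is at least one of the $M_l$. For a level, the rate is a minor of order $k+1$ to which Claim~\ref{cl:lower} applies. Each coordinate moves at rate at most $(dn)^d$. So the endpoint is within $4\gamma(dn)^d/\zeta\le r_0/2$ of $w'$, and Newton's method computes it.

\paragraph{Counting the steps.} Each full step moves some cluster $c$ by at least $R/8=\rho g_c/48$. Its neighbors are pinned or move in the opposite direction. So the smaller gap bordering it changes by at least a fraction $\rho/48$ of its value. There are at most $d+2$ gaps between clusters, and each is monotone along the edge and confined to $[\tau,1]$. Hence there are $O(d\log(1/\tau)/\rho)=W\cdot\poly$ steps. Each takes $\poly$ bit operations, which proves Lemma~\ref{lem:pivot}.\qed

\end{document}
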